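\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\src}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\IP}[2]{\langle #1,#2\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}
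\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[Closed minimal hypersurfaces with prescribed summands]{On closed minimal hypersurfaces in round spheres with prescribed connected summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a gluing theorem that turns any closed oriented immersed hypersurface of the round sphere $\Sp^{n+1}$, $n\geq 3$, into a closed immersed minimal hypersurface by attaching equators through shrinking necks. It follows that a closed oriented $n$-manifold is a connected summand of such a minimal hypersurface exactly when it is almost parallelizable. In particular, every closed oriented $3$-manifold occurs as a summand in $\Sp^{4}$, and for $n\geq4$ every finitely presented group occurs as a free factor of the fundamental group. We also obtain a Runge theorem: every compact piece of an oriented minimal hypersurface of $\Sp^{n+1}$ is a smooth limit of pieces of closed ones.
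\end{abstract}
\maketitle

\section{Introduction}

Let $\Sp^{n+1}\subset\R^{n+2}$ be the unit sphere. By a \textbf{closed minimal hypersurface} we mean a smooth minimal immersion of a closed connected oriented $n$-manifold into $\Sp^{n+1}$. Lawson \cite{Lawson} showed that for $n=2$ every genus occurs. It is a long-standing problem to understand which topology can occur when $n\geq3$.

The classical examples are isoparametric or come from symmetry reduction \cite{Otsuki,HL,Hsiang}. Even the $3$-torus was minimally embedded in $\Sp^4$ only recently, by Carlotto and Schulz \cite{CS}. Kapouleas and Zou \cite{KZ} obtained further examples in $\Sp^4$ by doubling the equator. These methods produce manifolds of special types. To our knowledge, it was not known whether a closed minimal hypersurface of $\Sp^4$, even an immersed one, can have a hyperbolic manifold in its prime decomposition. In this paper we determine all possible connected summands, in every dimension $n\geq 3$.

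\begin{definition}
A closed connected oriented manifold $N$ is \textbf{almost parallelizable} if the complement of a point is parallelizable. It is a \textbf{connected summand} of $\Sigma$ if $\Sigma$ is diffeomorphic to $N\#\Sigma'$ for some closed manifold $\Sigma'$.
\end{definition}

Our main result is the following gluing theorem. No smallness is assumed of the mean curvature of the initial hypersurface.

\begin{theorem}\label{T_main}
Let $n\geq3$, and let $X:N\to\Sp^{n+1}$ be a smooth immersion of a closed connected oriented $n$-manifold. Let $\Omega\subset N$ be a non-empty compact domain with smooth, possibly empty, boundary such that $X$ is minimal on $N\setminus\Omega$. Then for every sufficiently small $d>0$ there is a closed minimal hypersurface $X_d:\Sigma_d\to\Sp^{n+1}$ with the following properties.
\begin{enumerate}
\item $\Sigma_d$ is the connected sum of $N$ with finitely many copies of $N$, $\overline{N}$ and $S^1\times S^{n-1}$.
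\item $\Sigma_d$ contains the complement $N_d$ in $N$ of finitely many disjoint balls of radius $2d$ lying in $\Omega$. As $d\to0$, we have $\|X_d-X\|_{C^1(N_d)}\to0$, and $X_d\to X$ in $C^\infty_{loc}(N\setminus\Omega)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C_top}
Let $n\geq3$. A closed connected oriented $n$-manifold is a connected summand of a closed minimal hypersurface of $\Sp^{n+1}$ if and only if it is almost parallelizable. This includes all closed oriented $3$-manifolds, all closed spin $4$-manifolds and all homotopy spheres. For $n\geq4$, every finitely presented group is a free factor of the fundamental group of a closed minimal hypersurface of $\Sp^{n+1}$.
\end{corollary}

\begin{corollary}\label{C_runge}
Let $n\geq3$, let $X:M\to\Sp^{n+1}$ be a minimal immersion of a connected oriented non-compact $n$-manifold, and let $K\subset M$ be a compact domain. Then there are closed minimal hypersurfaces $X_i:\Sigma_i\to\Sp^{n+1}$ and embeddings $\iota_i:K\to\Sigma_i$ with $X_i\circ\iota_i\to X$ in $C^\infty(K)$.
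\end{corollary}

We stress that our hypersurfaces are immersed, and that their topology is prescribed only up to connected sum. The construction resembles the first of the following three lines of earlier work and draws on the other two.

\subsubsection*{Shrinking necks at regular zeros}
Shrinking necks also appear in the gluing theorem of Yan \cite{Yan} for $\mathbb{Z}_2$-harmonic $1$-forms. There, two sheets $\pm df$ are joined at a regular zero of $df$ by a shrinking Euclidean model whose potential has a tail of order $|y|^{2-n}$. Since $n\geq3$ the tail decays, and the gluing succeeds without changing the ambient metric. Our model, the catenoid, has a tail of the same order. If two equators have nearby poles $a,a'$, the differential of their height difference has two regular zeros, and we join the equators at one of them by a neck of size comparable to $|a-a'|$. Repeating this gives a chain of equators, which we call a \emph{string}. It is close to a piece of one of Otsuki's rotational hypersurfaces \cite{Otsuki}, and its poles behave like an elastic thread stretched along a geodesic. No theorem of \cite{Yan} is used below.

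\subsubsection*{Necks as sources}
The tail of a neck acts on each sheet as a point source. Fakhi and Pacard \cite{FP} used this to attach a half-catenoid to a minimal hypersurface of $\R^{n+1}$, and Aryan and McWeeney \cite{AM} iterated their construction. We attach about $d^{-n}$ necks to $N$ at once, so that their sources cancel the mean curvature on average. Removing an error by inserting many small bubbles is an idea familiar from Taubes \cite{Taubes} and Donaldson \cite{Donaldson}. For complete minimal surfaces of finite total curvature in Euclidean space, analogues of Corollary \ref{C_runge} were proved by L\'opez \cite{Lopez} and Alarc\'on--L\'opez \cite{AL} using the Weierstrass representation.

\subsubsection*{Balancing and closing up}
Spheres joined by necks along a balanced graph go back to Kapouleas' constant mean curvature surfaces \cite{Kap}; see \cite{BK,Butscher} for higher dimensions and \cite{KKS} for the flux. Our main difficulty is to close up an unbounded number of strings while keeping their necks on $N$, which are at distance about $d$, from colliding. We run the string issuing from $y\in N$ for a quarter of a great circle, so that it ends at an equator with pole $\pm X(y)$. This \emph{pivot} is held by $n+2$ stronger strings, which are closed up by a fixed finite group. Conservation of flux forces the axis of the first neck to pass through the pole of the pivot, up to an error $o(d)$. This keeps the neck in place.

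There is no loss of derivatives in our problem, so where \cite{Yan} uses the Nash--Moser theorem, we need only one application of the Schauder--Tychonoff theorem. All finite-dimensional parameters are truncated to small balls. We then use the flux to show that at a fixed point no truncation is active.

\subsection*{Notation}
Let $\omega$ be the volume of $S^{n-1}$, and put
\[
\gamma=\frac1{2(n-1)}\leq\frac14,\qquad \hh=\int_1^\infty\frac{dr}{\sqrt{r^{2n-2}-1}},\qquad \eps(m)=\Big(\frac{|m|}{\omega}\Big)^{1/(n-1)} .
\]
For a small $\kappa>0$, define exponents $p,q$ by $n/p=\kappa$ and $n/q=n-\kappa$. Constants $C$ are independent of $d$ and of the neck or equator under consideration. We write $a\lesssim b$, or $a=O_*(b)$, if $|a|\leq Cd^{-c\kappa}b$ with $c$ depending only on $n$. Only finitely many values of $c$ occur, and we fix $\kappa$ so that $(c+4)\kappa<\gamma/2$ for all of them. The parameter $d$ is always chosen last.

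\section{Preliminary}

In this section we describe the minimal surface equation near a great circle, on normal graphs, and on the model neck.

\subsection{Coordinates along a great circle}
A \textbf{frame} $F=(E,P,\nu)$ consists of orthonormal vectors $P,\nu\in\R^{n+2}$ and a linear isometry $E:\R^n\to\{P,\nu\}^\perp$. It defines coordinates
\[
(x,z)\mapsto Ex+\sqrt{1-r^2}\,(\cos z\,P+\sin z\,\nu),\qquad r=|x|<1,
\]
in which the round metric is $|dx|^2+(1-r^2)^{-1}(x\cdot dx)^2+(1-r^2)dz^2$. The shifted frame $F^t=(E,\cos t\,P+\sin t\,\nu,-\sin t\,P+\cos t\,\nu)$ gives the same coordinates with origin moved to $z=t$. The Euler--Lagrange operator for the area of a graph $z=U(x)$ is
\[
\cN(U)=\dv\cA(x,\nabla U),\qquad
\cA(x,\zeta)=\frac{\sqrt{1-r^2}\,\big(\zeta-(x\cdot\zeta)x\big)}{\sqrt{1+(1-r^2)(|\zeta|^2-(x\cdot\zeta)^2)}}.
\]
The map $\cA$ is $O(n)$-equivariant, even in $x$ and odd in $\zeta$.

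On the ball $B_d\subset\R^n$ we use the scaled norms
\[
\nn{\rho}_0=d^{-n/p}\|\rho\|_{L^p(B_d)},\qquad \nn{U}=\sum_{i=0}^2d^{i-2}\nn{\nabla^iU}_0 .
\]
Since $p>n$, we have $\sup|\nabla U|\leq Cd\nn{U}$. Let $\cP U$ be the harmonic function with the same boundary values as $U$, minus its own $1$-jet at the origin. The $L^p$ estimate for the Dirichlet problem gives $\nn{\cP U}\leq C\nn{U}$.

\begin{lemma}\label{L_match}
Suppose $\nn{U},\nn{U'}\lesssim1$. Then
\begin{equation}\label{E_Nlin}
\nn{\cN(U)-\cN(U')-\Delta(U-U')}_0\lesssim d^2\nn{U-U'}.
\end{equation}
If moreover $\cN(U)=\cN(U')$, $\cP U=\cP U'$, and $U,U'$ have the same $1$-jet at the origin, then $U=U'$.
\end{lemma}
\begin{proof}
Write $\cN(U)-\Delta U=a^{ij}(x,\nabla U)\partial_{ij}U+b(x,\nabla U)$. By the parities of $\cA$, we have $a=O(|x|^2+|\zeta|^2)$, $\partial_\zeta a=O(|\zeta|)$ and $\partial_\zeta b=O(|x|)$. This gives \eqref{E_Nlin}.

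Under the further hypotheses, $Z=U-U'$ has affine boundary values and zero $1$-jet. So $Z$ equals $Z_0$ minus the $1$-jet of $Z_0$, where $\Delta Z_0=\Delta Z$ and $Z_0|_{\partial B_d}=0$. Hence $\nn{Z}\leq C\nn{\Delta Z}_0\lesssim d^2\nn{Z}$, and $Z=0$.
\end{proof}

\subsection{Normal graphs and flux}
A \textbf{body} is either the given immersion of $N$ or an equator. For a body $X$ with unit normal $\nu$, put $X_u=\cos u\,X+\sin u\,\nu$, and let $\nu_u$ be the unit normal of $X_u$. Define $\cM(u)$ by requiring that the first variation of area in the direction $\dot u$ be $-\int\cM(u)\dot u\,dvol_X$. Then
\begin{equation}\label{E_M}
\cM(u)=H+Lu+Q(u),\qquad Q(u)=\dv Q_1(u,\nabla u)+Q_2(u,\nabla u).
\end{equation}
Here $H$ is the mean curvature of $X$, $L$ is the Laplacian plus a smooth potential, and $Q_1,Q_2$ are smooth and vanish to second order at $(u,\nabla u)=0$. On an equator $H=0$ and $L=\Delta+n$. When $\|u\|_{C^1}$ is small,
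\begin{equation}\label{E_Q}
\|Q(u)\|_{L^\beta}\leq C\|u\|_{C^1}\|u\|_{W^{2,\beta}},\qquad 1\leq\beta\leq p .
\end{equation}

\begin{lemma}\label{L_trans}
Suppose $\|u\|_{C^1}\lesssim d$ and $\|u\|_{W^{2,p}}\lesssim1$. In any frame of the form $(E,X_u(y),\nu_u(y))$, a neighborhood $D$ of $y$ of radius less than $2d$ is the graph over $B_d$ of a function $U$ with zero $1$-jet at the origin, and
\[
\nn{U}\leq C(1+d^{-\kappa}\|u\|_{W^{2,p}}).
\]
Each $\rho\in L^p(B_d)$ has a \textbf{transplant} $\src$, supported in $D$, such that $\cM(u)=\src$ on $D$ if and only if $\cN(U)=\rho$ on $B_d$. It satisfies
\[
\|\src\|_{L^p}\leq 2\|\rho\|_{L^p},\qquad \int\src\,dvol_X=\int\rho\,dx+O_*(d^2)\|\rho\|_{L^1}.
\]
\end{lemma}
\begin{proof}
Let $\pi$ be the $x$-coordinate of $X_u$. Near $y$ it is a $C^1$ diffeomorphism whose differential is $o(1)$-close to an isometry, and $|\nabla^2U|\circ\pi\leq C(1+|\nabla^2u|)$. Morrey's inequality gives the bound on $\nn{U}$, and hence $|\nabla U|\lesssim d$.

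Let $H_u$ and $dA$ be the mean curvature and area element of $X_u$. Then $\cM(u)\,dvol_X=H_u\IP{\partial_uX_u}{\nu_u}dA$ and $\pi^*(\cN(U)dx)=H_u\IP{\partial_z}{\nu_u}dA$. We therefore set
\[
\src\,dvol_X=\frac{\IP{\partial_uX_u}{\nu_u}}{\IP{\partial_z}{\nu_u}}\,\pi^*(\rho\,dx).
\]
The quotient is $1+O(|\nabla u|^2+|\nabla U|^2+d^2)=1+O_*(d^2)$.
\end{proof}

For a closed $(n-1)$-dimensional submanifold of a minimal hypersurface $X$, with unit conormal $\mathbf{n}$, the \textbf{flux} is
\[
\xi=\int X\wedge\mathbf{n}\in\Lambda^2\R^{n+2}.
\]
It depends only on the homology class, because $\Delta X=-nX$. For the cycle $\{|x|=r\}$ on a graph $z=U(x)$, with outward conormal, the $P\wedge\nu$ component of $\xi$ is the \textbf{vertical flux} $\int_{|x|=r}\cA(x,\nabla U)\cdot x/r$.

\subsection{Analysis on the model neck}\label{S_neck}
The radial solution of $\cN(\phi_\eps)=0$ with vertical flux $\omega\eps^{n-1}$ is given by
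\begin{equation}\label{E_phi}
\phi_\eps'(r)=\frac{\lambda}{(1-r^2)\sqrt{1-r^2-\lambda^2}},\qquad\lambda=(\eps/r)^{n-1}.
\end{equation}
We normalize it to vanish at the radius $\eps(1+O(\eps^2))$ at which $\phi_\eps'$ is infinite. The graphs $z=\pm\phi_\eps(r)$ together form a smooth minimal neck. After magnification by $\eps^{-1}$, it depends smoothly on $\eps^2$ on compact sets, and at $\eps=0$ it is the Euclidean catenoid $\cC$ of waist radius $1$ and half-height $\hh$. For $3\eps\leq r\leq\frac12$ we have $\phi_\eps'=\lambda(1-\lambda^2)^{-1/2}(1+O(r^2))$, and this relation may be differentiated. As $n\geq3$, for each fixed $r_0\in(0,\frac12]$ it follows that
\begin{equation}\label{E_height}
\phi_\eps(r_0)=\hh\eps+O(\eps^2).
\end{equation}

In the rest of this subsection, $r\geq1$ denotes the distance to the axis on $\cC$. Parametrize the magnified neck by a map $Z_\eps$ on $\cC_\eps=\cC\cap\{r\leq d/\eps\}$ that is smooth in $\eps^2$, is the inclusion for $\eps=0$, and preserves $x$ on the two ends $\{r\geq3\}$. Fix a vector field $T$ transverse to $\cC$ that equals $\partial_z$ on the upper end and $-\partial_z$ on the lower end. Fix also a smooth density on $\cC$ that equals $dx$ on the ends.

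Let $\cE_\eps(w)$ be the Euler--Lagrange operator, relative to this density, for the area of $Z_\eps+wT$ in the magnified round metric. Thus $\cE_\eps(0)=0$. Let $J$ be the linearization of $\cE_0$ at $0$, and write $|w|_k=\sum_{i\leq k}r^{i-k}|\nabla^iw|$. If $|w|_1$ is small, then
\begin{equation}\label{E_E}
|\cE_\eps(w)-Jw|\leq C(d^2+|w|_1)\,|w|_2\qquad\text{on }\cC_\eps .
\end{equation}
On $\{r\leq3\}$ this holds because $\cE_\eps$ is quasilinear and smooth in $\eps^2$. On the ends, $\cE_\eps(w)=\dv\cA(\eps x,\nabla\tilde\phi_\eps+\nabla w)$ with $\tilde\phi_\eps(r)=\eps^{-1}\phi_\eps(\eps r)$. There \eqref{E_E} follows from Taylor's formula, since $\cA$ is even in its first argument, $\eps r\leq d$, and for $k=1,2$
\[
\nabla^k\tilde\phi_0=O(r^{2-n-k}),\qquad\nabla^k(\tilde\phi_\eps-\tilde\phi_0)=O(\eps^2r^{4-n-k}).
\]
The same formula gives
\begin{equation}\label{E_J}
|Jw-\Delta w|\leq Cr^{2-2n}|w|_2\qquad\text{on the ends.}
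\end{equation}

Let $\mathcal W$ and $\mathcal L$ be the spaces of functions on $\cC$ with norms
\[
\|w\|_{\mathcal W}=\big\|r^{1/2-n/p}|w|_2\big\|_{L^p},\qquad\|g\|_{\mathcal L}=\big\|r^{1/2-n/p}g\big\|_{L^p}.
\]
The Sobolev inequality on dyadic annuli gives $|w|_1\leq Cr^{1/2}\|w\|_{\mathcal W}$, and the same holds on $\cC_\eps$ with a uniform constant. The next fact is standard (compare \cite{FP}); a proof is given in Appendix A.

\begin{proposition}\label{P_G}
The operator $J:\mathcal W\to\mathcal L$ has a bounded right inverse $G$.
\end{proposition}

\section{Ansatz for the gluing model}

For each small $d$ we now build a finite tree of bodies with root $N$. Each edge is a neck joining a \textbf{parent} body to a \textbf{child} body. We first specify reference positions, and then the unknowns that perturb them.

\subsection{Strings and pivots}\label{S_strings}
A \textbf{string} is specified by a unit speed geodesic $\cc^0:[0,\theta]\to\Sp^{n+1}$, a \textbf{tension} $\tau>0$, a sign $s$, and an initial body $B_0$. Put $\ell=\lceil\theta/(2\hh\,\eps(\tau))\rceil$. For $1\leq i\leq\ell$ the string contains:
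\begin{itemize}
\item an equator $B_i$, with reference pole and unit normal $\cc^0(i\theta/\ell)$;
\item a neck with parent $B_{i-1}$, child $B_i$, sign $s_i=(-1)^{i-1}s$, and \textbf{reference force} $Y^0=\tau\,\dot\cc^0((i-1)\theta/\ell)$.
\end{itemize}
The reference position of this neck on its parent is $s_iY^0/\tau$. Its position on its child is the \textbf{entry point} $y_{B_i}=s_i\dot\cc^0(i\theta/\ell)$. For $1\leq i<\ell$, the two reference positions on $B_i$ are antipodal.

\subsubsection*{Load strings}
Fix $\Lambda>\sup_N|H|$ such that the operator
\[
L-V\quad\text{on }N,\qquad V=\tfrac{4(n-1)}{\pi}\Lambda\mathbf 1_\Omega,
\]
is invertible. This excludes only a discrete set of $\Lambda$, by the analytic Fredholm theorem. Indeed, for non-real $\Lambda$ an element of the kernel vanishes on $\Omega$, hence everywhere by unique continuation.

Take a maximal $40d$-separated set among the points of $\Omega$ at distance at least $20d$ from $N\setminus\Omega$. Its Voronoi cells partition $\Omega$ into sets $\Omega_j$ of diameter at most $Cd$, each containing a ball of radius $20d$. In this ball choose two points $y_j^\pm$ at distance $10d$ from the center, in opposite directions. Give them the reference masses
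\[
m_j^\pm=\pm\Lambda|\Omega_j|+\tfrac12\int_{\Omega_j}H .
\]
These have sign $\pm$ and size comparable to $d^n$, and
\begin{equation}\label{E_masses}
m_j^++m_j^-=\int_{\Omega_j}H,\qquad|m_j^+|+|m_j^-|=2\Lambda|\Omega_j|.
\end{equation}
For each of these points $y^0$, with reference mass $m^0$ of sign $s$, we attach to $N$ the string with sign $s$, tension $\tau=|m^0|$ and geodesic
\[
\cc^0(\vartheta)=\cos\vartheta\,\nu(y^0)+s\sin\vartheta\,X(y^0),\qquad0\leq\vartheta\leq\pi/2 .
\]
We call it a \textbf{load string}. Its last equator is a \textbf{pivot}, with reference pole $b^0=sX(y^0)$.

\subsubsection*{Anchor strings}
Let $\mathcal R\subset\Sp^{n+1}$ consist of the vectors $\pm e_i$ and $(\pm e_i\pm e_j)/\sqrt2$, $i\neq j$. For $\alpha\in\mathcal R$, the involution $\sigma_\alpha=2\alpha\alpha^{\top}-I$ is a signed permutation matrix. These involutions generate a finite group $\Gamma$.

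\begin{lemma}\label{L_basis}
There is $c_*>0$ such that every $b\in\Sp^{n+1}$ can be written as $b=\sum_{k=0}^{n+1}c_k\alpha_k$, where $\alpha_0,\dots,\alpha_{n+1}\in\mathcal R$ form a basis and all $c_k\geq c_*$.
\end{lemma}
\begin{proof}
After permuting coordinates, $b_1,\dots,b_l$ are the non-zero coordinates of $b$. Consider the basis
\[
e_1,\dots,e_{l-1},\quad e_l+e_{l+1},\ \dots,\ e_{n+1}+e_{n+2},\quad e_{n+2}.
\]
The vector $e_l$ is the alternating sum of its last $n+3-l$ members, so no coordinate of $b$ in this basis vanishes. Normalize the vectors and change their signs as necessary. Positivity of the coordinates is an open condition on $b$, so compactness gives $c_*$.
\end{proof}

Apply the lemma to the reference pole $b^0$ of a pivot. Write $\alpha_k=\cos\theta_k\,b^0+\sin\theta_k\,\bt_k$, where $\theta_k\in(0,\pi)$ and $\bt_k\perp b^0$ is a unit vector. Then
\begin{equation}\label{E_rel}
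\sum c_k\cos\theta_k=1,\qquad\sum c_k\sin\theta_k\,\bt_k=0 .
\end{equation}
The $n+2$ vectors $\bt_k$ span $(b^0)^\perp$, so this is their only linear relation, and no two of them are parallel. By compactness these properties hold uniformly in $b^0$, and the $\theta_k$ stay in a compact subset of $(0,\pi)$. We can therefore choose tensions with
\begin{equation}\label{E_tension}
\tau_k=d^{n-2\kappa}c_k\sin\theta_k+O(d^n),\qquad\sum\tau_k\bt_k=\tau\,\dot\cc^0(\pi/2).
\end{equation}
For $0\leq k\leq n+1$ we attach to the pivot an \textbf{anchor string} of tension $\tau_k$ along the shortest geodesic from $b^0$ to $\alpha_k$. Its sign is chosen so that the reference position $\pm\bt_k$ of its first neck is at distance at least $\pi/2$ from the entry point of the pivot. Its last equator is called \textbf{terminal}.

For $(b,\alpha)$ near $(b^0,\alpha_k)$, let $\bt(b,\alpha)$ be the unit vector at $b$ pointing towards $\alpha$, and put
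\[
\cY_k(b,\alpha)=\tau_k\big(\dist(b,\alpha)/\theta_k\big)^{n-1}\,\bt(b,\alpha).
\]
This will approximate the force exerted at $b$ by the $k$-th anchor string when it ends at $\alpha$. Note that $\cY_k(b,\cdot)$ is injective.

\begin{lemma}\label{L_stiff}
The covariant derivative at $b^0$ of the vector field $\Phi(b)=\sum_k\cY_k(b,\alpha_k)$ is $-\mathsf H$, where $\mathsf H$ is symmetric and $\frac12d^{n-2\kappa}I\leq\mathsf H\leq Cd^{n-2\kappa}I$.
\end{lemma}
\begin{proof}
The formula for the Hessian of the distance function gives
\[
\mathsf H=\Big(\sum\tau_k\cot\theta_k\Big)I+\sum\tau_k\Big(\frac{n-1}{\theta_k}-\cot\theta_k\Big)\bt_k\bt_k^{\top}.
\]
The second sum is non-negative, since $\cot\theta<1/\theta$ on $(0,\pi)$. By \eqref{E_rel} and \eqref{E_tension}, $\sum\tau_k\cot\theta_k=d^{n-2\kappa}+O(d^n)$.
\end{proof}

\subsection{The space of unknowns}
On each equator, the reference positions of the necks are separated by a distance independent of $d$. Fix $\eta>0$ small compared with this distance and with $\min(\theta_k,\pi-\theta_k)$. Let $A$ be a large constant, to be chosen in Proposition \ref{P_fix}.

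\begin{definition}\label{D_K}
The set $\cK$ consists of the following data.
\begin{enumerate}
\item A function $u$ on $N$ with $\|u\|_{W^{2,p}}\leq A$ and $\|u\|_{C^{1,\kappa}}\leq Ad^{1-\kappa}$.
\item For each equator $B$, a rotation $R_B\in SO(n+2)$ with $|\log R_B|\leq\eta$, and a function $u_B$ with
\[
\|u_B\|_{W^{2,\beta}}\leq A\tau_Bd^{n/\beta-n},\qquad\beta\in\{q,p\}.
\]
Here $\tau_B$ is the largest tension of a neck at $B$. If $B$ is terminal, we require $u_B(-y)=u_B(y)$.
\item For each neck of tension $\tau$ whose parent is an equator, a vector $Y$ orthogonal to the reference pole of the parent. For the first neck of an anchor string with $k\geq1$, we require $|Y-Y^0|\leq d^{1/2}\tau$. Otherwise we require $|Y-Y^0|\leq\eta\tau$, and call $Y$ the \textbf{balancing vector} of the parent.
\item For each load string, a vector $\hat b\in T_{b^0}\Sp^{n+1}$ with $|\hat b|\leq d$.
\item For each neck, a function $v\in\mathcal W$ with $\|v\|_{\mathcal W}\leq d^{1+3\gamma/2}$, and two harmonic functions $f_\pm$ on $B_d$ with zero $1$-jet at the origin and $\nn{f_\pm}\leq d^{-3\kappa}$.
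\end{enumerate}
\end{definition}

Every non-terminal equator has exactly one balancing vector. With $\log R_B$ as coordinate, $\cK$ is a closed bounded convex subset of a separable reflexive Banach space. By H\"older's inequality, the bound in (2) holds for all $\beta\in[q,p]$. Taking $n/\beta=1-\kappa$, $2-\kappa$ and $n-\kappa$, and using the Sobolev embedding, we obtain
\begin{equation}\label{E_uB}
\|u_B\|_{C^1}\lesssim d,\qquad\|u_B\|_{C^0}\lesssim d^2,\qquad\|u_B\|_{W^{2,q}}\lesssim d^n .
\end{equation}

An element of $\cK$ places $N$ at $X_u$ and each equator $B$ at $R_BX_{u_B}$. The \textbf{pole} of $B$ is the image of its reference pole under $R_B$. Each neck, of sign $s$, receives a position $y$ on its parent and a \textbf{mass} $m$ as follows. If the parent is an equator, then $y=sY/|Y|$ and $m=s|Y|$. If the parent is $N$, we define $(y,t)$ near $(y^0,0)$, and then $m$, by
\begin{equation}\label{E_load}
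\begin{split}
\exp_{b^0}\hat b&=s\cos t\,X(y)-\sin t\,\nu(y),\\
m&=m^0\Big(1+\tfrac2\pi\big(su(y)+t\big)\Big)^{n-1}.
\end{split}
\end{equation}
The right side of the first equation has isometric differential at $(y^0,0)$. Hence $\dist(y,y^0)\leq2d$ and $|t|\leq2d$.

On every body, the balls of radius $2d$ about the neck positions are therefore disjoint, and on $N$ they lie in the respective cells. Every neck, with $\eps=\eps(m)$, satisfies
\begin{equation}\label{E_eps}
C^{-1}d^n\leq|m|\leq Cd^{n-2\kappa},\qquad C^{-1}d^{1+2\gamma}\leq\eps\lesssim d^{1+2\gamma}.
\end{equation}

Next we choose frames. For each string, fix an isometry of $\R^n$ onto the orthogonal complement of the plane of $\cc^0$. Projecting it to $\{P,\nu\}^\perp$ and applying the Gram--Schmidt process, we complete each orthonormal pair $(P,\nu)$ near that plane to a frame $F(P,\nu)$. For a neck of the string, let $(P,\nu)$ be the position and unit normal of the placed parent at $y$. Its \textbf{parent}, \textbf{central} and \textbf{child frames} are
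\[
F=F(P,\nu),\qquad F^{-s\phi_\eps(d)},\qquad F^{-2s\phi_\eps(d)}.
\]
Let $U_s$ be the graph function of the placed parent in the frame $F$. For the child $B$, let $U_{-s}$ be the graph function of $X_{u_B}$ in the frame $F_B=F(X_{u_B}(y_B),\nu_{u_B}(y_B))$. By Lemma \ref{L_trans},
\begin{equation}\label{E_U}
\nn{U_\pm}\leq CAd^{-2\kappa}.
\end{equation}
Let $\widetilde R_B$ be the orthogonal map carrying $F_B$ to the child frame of the neck. It is within $C\eta$ of the identity, so $\log\widetilde R_B$ is defined when $\eta$ is small.

\subsection{Estimates for necks and sources}
Fix a neck. Let $\chi_\pm$ be cutoff functions on $\cC$, supported in the upper and lower end respectively, and equal to $1$ there for $r\geq4$. On $\cC_\eps$ put
\[
\hat f=\chi_+\eps^{-1}f_+(\eps x)-\chi_-\eps^{-1}f_-(\eps x),\qquad w=\hat f+v .
\]
We place the neck at $\eps(Z_\eps+wT)$ in the coordinates of its central frame. Over $4\eps\leq|x|\leq d$ it consists of the graph of $W_s$ in the parent frame and the graph of $W_{-s}$ in the child frame, where
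\[
W_\pm=f_\pm\pm\big(\phi_\eps-\phi_\eps(d)+\eps v_\pm(x/\eps)\big)
\]
and $v_\pm$ are the restrictions of $v$ to the two ends.

\begin{lemma}\label{L_neck}
On $\cC_\eps$ we have
\[
|w|_1\lesssim d^{1+\gamma}r^{1/2}\lesssim d,\qquad\|\mathbf 1_{\cC_\eps}(\cE_\eps(w)-Jv)\|_{\mathcal L}\lesssim d^{1+2\gamma}.
\]
\end{lemma}
\begin{proof}
The functions $f_\pm$ are harmonic with zero $1$-jet. So $|\hat f|_2\lesssim\eps$ holds pointwise for $r\leq d/(2\eps)$, and in $L^p$ average on the rest of $\cC_\eps$. By \eqref{E_eps}, the $\mathcal W$-norm of $\hat f$ on $\cC_\eps$ is $\lesssim\eps(d/\eps)^{1/2}\lesssim d^{1+\gamma}$. The same bound holds for $w$, which gives the first estimate.

Write $\cE_\eps(w)-Jv=(\cE_\eps(w)-Jw)+J\hat f$. By \eqref{E_E}, the first term has norm $\lesssim d^{2+\gamma}$. By \eqref{E_J} and harmonicity, $|J\hat f|\leq Cr^{2-2n}|\hat f|_2$. So the second term has norm $\lesssim\eps\lesssim d^{1+2\gamma}$.
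\end{proof}

We now fill in the hole in each sheet. Let $\chi(x/d)$ be a cutoff that vanishes on $B_{d/4}$ and equals $1$ outside $B_{d/2}$, and put
\[
\widehat W_\pm=f_\pm+\chi(x/d)(W_\pm-f_\pm).
\]
This function is defined on all of $B_d$ and has zero $1$-jet at the origin. Let $\mu_\pm$ be the vertical flux of $W_\pm$ through $\{|x|=4\eps\}$. Define
\[
\rho_\pm=\mathbf 1_{B_{d/2}}\big(\cN(\widehat W_\pm)+k_\pm\big),
\]
where the constant $k_\pm$ is chosen so that $\int\rho_\pm=\mu_\pm$. The \textbf{sources} of the neck are the transplant of $\rho_s$ to the parent and the transplant of $\rho_{-s}$ to the child, in the frames used to define $U_\pm$.

\begin{lemma}\label{L_source}
For small $d$, both sources satisfy $\|\src\|_{L^\beta}\leq C|m|d^{n/\beta-n}$ for $1\leq\beta\leq p$, with $C$ independent of $A$. Moreover $\int\src=m+O_*(d^{n+1+\gamma})$ on the parent, and $\int\src=-m+O_*(d^{n+1+\gamma})$ on the child.
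\end{lemma}
\begin{proof}
On $B_d\setminus B_{d/4}$, the scaled norm of $\phi_\eps-\phi_\eps(d)$ is at most $C|m|d^{-n}$, by \eqref{E_phi}. The scaled norm of $\eps v_\pm(x/\eps)$ there is at most $Cd^{-1}(d/\eps)^{1/2}\|v\|_{\mathcal W}\leq Cd^{\gamma/2}$. Hence
\begin{equation}\label{E_fill}
\nn{\widehat W_\pm-f_\pm}\leq C|m|d^{-n}.
\end{equation}
Since $\Delta f_\pm=0$, \eqref{E_Nlin} gives $\nn{\cN(\widehat W_\pm)}_0\leq C|m|d^{-n}$. Lemma \ref{L_neck} at $r=4$ gives $\mu_\pm=\pm|m|(1+O_*(d^{1+\gamma}))$. It follows that $|k_\pm|\leq C|m|d^{-n}$. Now apply Lemma \ref{L_trans} and H\"older's inequality.
\end{proof}

Let $S_N$ and $S_B$ be the sums of the sources on $N$ and on $B$. For terminal $B$, we also include in $S_B$ the image of its one source under $y\mapsto-y$.

\section{The fixed point argument and closing up}

\subsection{Setting up the gluing problem}
We define a map $\cT$ on $\cK$. Below, $\Proj$ denotes the nearest point projection onto the ball in which the variable in question ranges.

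For each neck, and for $N$, we set
\begin{gather}
v\mapsto-G\big(\mathbf 1_{\cC_\eps}(\cE_\eps(w)-Jv)\big),\qquad f_\pm\mapsto\cP\big(U_\pm-\widehat W_\pm+f_\pm\big),\label{T_neck}\\
u\mapsto(L-V)^{-1}\big(S_N-H-Vu-Q(u)\big).\label{T_N}
\end{gather}
For an equator $B$, put $g_B=S_B-Q(u_B)$. Let $g_B^\perp$ be the component of $g_B$ orthogonal to the linear functions, which form the kernel of $\Delta+n$. We set
\begin{equation}\label{T_B}
\begin{gathered}
u_B\mapsto(\Delta+n)^{-1}g_B^\perp,\qquad\log R_B\mapsto\Proj(\log\widetilde R_B),\\
Y\mapsto\Proj\Big(Y-\int_Bg_B(y)\,y\Big).
\end{gathered}
\end{equation}
The last rule applies to the balancing vector when $B$ is not terminal. If $B$ is terminal, then $g_B$ is even, so $g_B^\perp=g_B$.

Finally, consider a pivot, with rotation $R$ and pole $b$. Let $Y_k$ be the vector of the first neck of its $k$-th anchor string, so that $Y_0$ is its balancing vector. Let $\hat\alpha_k$ be the pole of the terminal equator of that string, and put
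\[
D_k=\cY_k(b,\alpha_k)-\cY_k(b,\hat\alpha_k)\in T_b\Sp^{n+1}.
\]
With $\mathrm{pr}$ the orthogonal projection onto $T_{b^0}\Sp^{n+1}$, we set
\begin{equation}\label{T_close}
Y_k\mapsto\Proj(Y_k+R^{-1}D_k)\quad(k\geq1),\qquad\hat b\mapsto\Proj(\hat b+\mathsf H^{-1}\mathrm{pr}\,D_0).
\end{equation}

\begin{proposition}\label{P_fix}
If $A$ is large and then $d$ is small, $\cT$ has a fixed point in $\cK$.
\end{proposition}
\begin{proof}
We first show that $\cT(\cK)\subset\cK$. This is automatic for the finite-dimensional variables. By Lemma \ref{L_neck}, the new $v$ has norm $\lesssim d^{1+2\gamma}$, which is less than $d^{1+3\gamma/2}$. By \eqref{E_U} and \eqref{E_fill}, the new $f_\pm$ have norm at most $CAd^{-2\kappa}\leq d^{-3\kappa}$.

In the rest of the proof $C$ is independent of $A$, provided $d$ is small depending on $A$. Lemma \ref{L_source}, \eqref{E_Q} and \eqref{E_uB} give $\|g_B\|_{L^\beta}\leq C\tau_Bd^{n/\beta-n}$ for $\beta\in\{q,p\}$. The elliptic $L^\beta$ estimate gives the same bound for the $W^{2,\beta}$ norm of the new $u_B$. On $N$ there are $O(d^{-n})$ sources with disjoint supports, so $\|S_N\|_{L^p}\leq C$. Hence the new $u$ has $W^{2,p}$ norm at most $C$.

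To bound its $C^{1,\kappa}$ norm, write $S_N-H-Vu=\sum_jg_j$ with $g_j$ supported in $\Omega_j$. Then $\|g_j\|_{L^p}\leq Cd^{n/p}$. By \eqref{E_load}, each of the two necks in $\Omega_j$ has mass
\[
m=m^0+\tfrac{2(n-1)}\pi|m^0|\,\bar u_j+O(d^{n+1}),
\]
where $\bar u_j$ is the average of $u$ on $\Omega_j$. Together with \eqref{E_masses}, the definition of $V$ and Lemma \ref{L_source}, this gives $|\int g_j|\leq Cd^{n+1}$. So after subtracting a constant of size $O(d)$ on $\Omega_j$, the function $g_j$ has integral zero.

By Bogovski\u{\i}'s theorem \cite[Section III.3]{Galdi}, an $L^p$ function $g$ of integral zero on a ball is the divergence of a vector field $\mathbf F\in W^{1,p}_0$ with $\|\nabla\mathbf F\|_{L^p}\leq C\|g\|_{L^p}$, where $C$ is independent of the radius. Apply this in a coordinate ball of radius $Cd$ containing $\Omega_j$. By Morrey's inequality, the resulting field has $C^{0,\kappa}$ norm at most $Cd^{1-\kappa}$. These balls have bounded overlap. The terms $Q_1,Q_2$ in \eqref{E_M} have $C^{0,\kappa}$ norm at most $CA^2d^{2-2\kappa}$. Therefore
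\[
S_N-H-Vu-Q(u)=\dv\mathbf F+g,\qquad\|\mathbf F\|_{C^{0,\kappa}}+\|g\|_{L^\infty}\leq Cd^{1-\kappa}.
\]
The $C^{1,\kappa}$ estimate for equations in divergence form \cite[Theorem 8.32]{GT} and the invertibility of $L-V$ bound the $C^{1,\kappa}$ norm of the new $u$ by $Cd^{1-\kappa}$. We choose $A$ larger than these constants.

The set $\cK$ is convex, and it is compact and metrizable in the weak topology. Along a weakly convergent sequence in $\cK$, all the functions converge in $C^1$ on compact sets. Hence the positions, masses and frames converge. The maps $\pi$ of Lemma \ref{L_trans} and the functions $U_\pm$ converge in $C^1$, and the $U_\pm$ also converge weakly in $W^{2,p}$.

The operators $\cE_\eps$, $\cN$ and $Q$ are affine in the second derivatives, with coefficients that converge uniformly. Their values therefore converge weakly in $L^p$. Weak convergence is preserved by the rescalings, the cutoffs and the transplants, as one sees by testing against continuous functions. It is also preserved by bounded linear operators. Thus $\cT$ is weakly continuous, and the Schauder--Tychonoff theorem applies.
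\end{proof}

From now on we work at a fixed point, and constants may depend on $A$. We call a body \textbf{solved} if $\cM(u_B)=S_B$. We call an equator \textbf{attached} if $R_B=\widetilde R_B$. By \eqref{T_N} and \eqref{T_B}, $N$ and all terminal equators are solved.

Let $B$ be a non-terminal equator whose incoming neck has mass $m$. By Lemma \ref{L_source}, \eqref{E_Q} and \eqref{E_uB}, its balancing vector satisfies
\begin{equation}\label{E_moment}
Y-\int_Bg_B(y)\,y=m\,y_B-\sum_{k\geq1}Y_k+O_*(d^{n+1}),
\end{equation}
where the sum is present only for pivots. If this vector lies in the ball allowed for $Y$, then $\int g_B(y)y=0$ by \eqref{T_B}, and $B$ is solved.

\begin{lemma}\label{L_glue}
Every neck is minimal. If its parent is solved, then $U_s=W_s$ on $B_d\setminus B_{d/2}$. If its child is solved, then $U_{-s}=W_{-s}$ on $B_d\setminus B_{d/2}$.
\end{lemma}
\begin{proof}
Applying $J$ to the first rule in \eqref{T_neck} gives $\cE_\eps(w)=0$ on $\cC_\eps$. So the vertical flux of $W_\pm$ through $\{|x|=d/2\}$ equals $\mu_\pm$. By the divergence theorem $k_\pm=0$, and hence $\rho_\pm=\cN(\widehat W_\pm)$ on all of $B_d$. Since $\cP f_\pm=f_\pm$, the second rule in \eqref{T_neck} gives $\cP U_\pm=\cP\widehat W_\pm$. If the corresponding body is solved, then also $\cN(U_\pm)=\rho_\pm$. Lemma \ref{L_match} now gives $U_\pm=\widehat W_\pm$.
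\end{proof}

Remove the graph over $B_{d/2}$ from a solved parent, or from a solved and attached child. By the lemma, the remaining part overlaps the neck in an annulus. Their union is minimal away from the other sources, and smooth by elliptic regularity. In this case we say that the body is \textbf{joined} to the neck.

\subsection{Flux and the length of a string}
A string has about $\eps^{-1}$ necks, so the errors in \eqref{E_moment} cannot simply be summed along it. We use conservation of flux instead. Let $\xi$ be the flux through a neck, with conormal pointing towards the parent. The unperturbed neck has flux $mP\wedge\nu$, by $O(n)$-invariance. Evaluating at $r=4$ and using Lemma \ref{L_neck}, we find
\begin{equation}\label{E_flux}
\xi=mP\wedge\nu+O_*(d^{n+1+\gamma}).
\end{equation}
The bivector $P\wedge\nu$ is the same for the three frames of the neck. We write $(E,P_c,\nu_c)$ for the central frame.

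\begin{lemma}\label{L_step}
Suppose an equator with pole $a$ is joined to a neck of sign $s$. Then:
\begin{enumerate}
\item $\xi=Y'\wedge a+O_*(d^{2n})$ for some $Y'\perp a$;
\item $\IP{sP_c}{a}=\mp\hh\eps\,(1+O_*(d^{1+\gamma}))$, with the upper sign for the parent and the lower sign for the child;
\item $a=\nu+O_*(d^{1+\gamma})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $r_0>0$, independent of $d$, that is small compared with the distances between the sources on an equator. At distance at least $r_0/4$ from the sources, $\cM(u_B)=0=\cM(0)$. So $u_B$ solves there a homogeneous linear elliptic equation with uniformly H\"older continuous coefficients. Interior estimates and \eqref{E_uB} give
\begin{equation}\label{E_far}
|u_B|+|\nabla u_B|\lesssim d^n\quad\text{at distance at least $r_0/2$ from the sources.}
\end{equation}

(1) Compute $\xi$ on the graph over the sphere of radius $r_0$ about the neck position in the equator $a^\perp$. Let $y$ and $\mathbf n_0$ be the position and conormal of this sphere. Up to errors $O_*(d^{2n})$, the position on the graph is $y+u_Ba$, the conormal is $\mathbf n_0+(\partial_{\mathbf n_0}u_B)a$, and the volume element is unchanged. Since $\int y\wedge\mathbf n_0=0$, assertion (1) follows.

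(2) By reflection in $z$, it suffices to treat the upper sheet and to show that $\IP{P_c}a=-\hh\eps(1+O_*(d^{1+\gamma}))$. By \eqref{E_uB}, $a=\nu_c+O_*(d)$. In the central frame, the neck and the body therefore form a minimal graph
\[
z=\phi_\eps(r)+\psi(x),\qquad4\eps\leq r\leq r_0 .
\]
We have $|\nabla\psi|\lesssim d$. For $r\leq d$ this is Lemma \ref{L_neck}, and for $r\geq d$ it follows from \eqref{E_uB} and \eqref{E_phi}. Lemma \ref{L_neck} also gives $|\psi|\lesssim\eps d^{1+\gamma}$ at $r=4\eps$.

Since $\cA$ is $O(n)$-equivariant and odd in $\zeta$,
\[
\big(\cA(x,\nabla\phi_\eps+\nabla\psi)-\cA(x,\nabla\phi_\eps)\big)\cdot\frac xr=k(r)\,\partial_r\psi+O\big((\phi_\eps'+|\nabla\psi|)|\nabla\psi|^2\big),
\]
with $k(r)\geq C^{-1}$. The vertical flux of the graph is independent of $r$ and equals $\omega\eps^{n-1}(1+O_*(d^{1+\gamma}))$. Averaging over the sphere of radius $r$, we find that the spherical mean $\bar\psi$ satisfies
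\[
|\bar\psi'(r)|\lesssim d^{1+\gamma}(\eps/r)^{n-1}+d^3 .
\]
As $3\gamma<1$, we have $d^n\leq d^3\leq C\eps d^{1+\gamma}$. Integrating, we get $|\bar\psi(r_0)|\lesssim\eps d^{1+\gamma}$. By \eqref{E_height} and \eqref{E_far}, the mean height of the equator $a^\perp$ over $\{r=r_0\}$ is thus $\hh\eps(1+O_*(d^{1+\gamma}))$.

Write $\IP{P_c}a=-\varrho\sin z_*$ and $\IP{\nu_c}a=\varrho\cos z_*$, where $\varrho=1+O_*(d^2)$. The equator $a^\perp$ has the equation
\[
\IP{Ex}a+\varrho\sqrt{1-r^2}\,\sin(z-z_*)=0 .
\]
On it $z-z_*$ is an odd function of $x$, so its mean height is $z_*$. This proves (2).

(3) By (1) and \eqref{E_flux}, $a$ is within $O_*(d^{1+\gamma})$ of the plane spanned by $P_c$ and $\nu_c$. It is close to $\nu_c$, and its $P_c$ component is $O(\eps)$ by (2). Since $\nu-\nu_c=O(\eps)$, assertion (3) follows.
\end{proof}

\begin{proposition}\label{P_string}
Consider a string with data $\cc^0,\theta,\tau,s$ whose initial body is solved. Let $m$ be the mass of its first neck, let $F(P,\nu)$ be the parent frame of that neck, and put
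\[
\cc(\vartheta)=\cos\vartheta\,\nu+s\sin\vartheta\,P,\qquad
\delta=|\nu-\cc^0(0)|+|sP-\dot\cc^0(0)|+\big||m|/\tau-1\big| .
\]
Suppose $\delta\leq d^{1/3}$. Then every equator $B_i$ of the string is attached and solved, and $|R_{B_i}-I|\leq C\delta+O_*(d)$. All necks of the string have the same flux. The pole of the last equator is
\begin{equation}\label{E_end}
\cc\big(\theta\,(|m|/\tau)^{1/(n-1)}\big)+O_*(d^{1+\gamma}).
\end{equation}
If the last equator is a pivot, then $|Y_0-\tau_0\bt_0|\leq C(\delta+d^{1/2})\tau_0$.
\end{proposition}
\begin{proof}
Put $\eps=\eps(m)$. Let $a_i$ be the pole of $B_i$, and let $m_i,P_i,\nu_i$ be the data of the $i$-th neck.

\emph{Step 1.} Suppose that $B_1,\dots,B_i$ are attached and solved. We claim that
\begin{equation}\label{E_ai}
a_i=\cc(2\hh\eps i)+O_*(d^{1+\gamma}),
\end{equation}
with a constant independent of $i$. By Lemma \ref{L_glue}, the first $i$ necks have the same flux $\xi$. By \eqref{E_flux}, their sizes are all $\eps(1+O_*(d^{1+\gamma}))$.

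Let $\Pi$ be the plane of the bivector $Y'\wedge a_1$ from Lemma \ref{L_step}(1). Since $|\xi|\geq C^{-1}d^n$, that lemma shows that $a_1,\dots,a_i$ are all within $O_*(d^n)$ of $\Pi$. By \eqref{E_flux}, the geodesic $\cc$ and the centers of the necks are within $O_*(d^{1+\gamma})$ of $\Pi$.

Let $\vartheta(\cdot)$ be the angle of the projection to $\Pi$, increasing along $\cc$. Let $P_c$ be the center of the $j$-th neck, where $2\leq j\leq i$. By \eqref{E_flux} and Lemma \ref{L_step}(3), the angle $\vartheta(s_jP_c)$ exceeds both $\vartheta(a_{j-1})$ and $\vartheta(a_j)$ by approximately $\pi/2$. For $a=a_{j-1}$ and $a=a_j$ we have
\[
\IP{s_jP_c}a=(1+O_*(d^2))\cos\big(\vartheta(s_jP_c)-\vartheta(a)\big)+O_*(d^{n+1}).
\]
Lemma \ref{L_step}(2) therefore gives
\[
\vartheta(a_j)-\vartheta(a_{j-1})=2\hh\eps\,(1+O_*(d^{1+\gamma})).
\]
Also $a_1=\cc(2\hh\eps)+O_*(d^{1+\gamma})$, by Lemma \ref{L_step}(3). Summing over at most $\ell\leq C/\eps$ values of $j$ proves \eqref{E_ai}.

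\emph{Step 2.} Suppose that $B_1,\dots,B_{i-1}$ are attached and solved, where $1\leq i\leq\ell$. The $i$-th neck then has the same flux as the first, so
\[
m_iP_i\wedge\nu_i=mP\wedge\nu+O_*(d^{n+1+\gamma}).
\]
If $i\geq2$, then $\nu_i=a_{i-1}+O_*(d^{1+\gamma})$ by Lemma \ref{L_step}(3). Using \eqref{E_ai}, we see that $(\nu_i,s_iP_i)$ is within $O_*(d^{1+\gamma})$ of $(\cc,\dot\cc)(2\hh\eps i)$. Hence it is within $C\delta+O_*(d)$ of $(\cc^0,\dot\cc^0)(i\theta/\ell)$. This also holds for $i=1$.

It follows from \eqref{E_uB} that $|\widetilde R_{B_i}-I|\leq C\delta+O_*(d)$. So the projection in the rule for $R_{B_i}$ is inactive, and $B_i$ is attached. Moreover $m_i=s_i\tau(1+O(\delta)+O_*(d))$.

If $i<\ell$, the right side of \eqref{E_moment} is therefore within $o(\tau)$ of the reference force $\tau\dot\cc^0(i\theta/\ell)$. If $B_i$ is a pivot, it is within $C(\delta+d^{1/2})\tau_0$ of $\tau_0\bt_0$, by \eqref{E_tension} and Definition \ref{D_K}(3). In both cases it lies in the allowed ball, so it equals the balancing vector and $B_i$ is solved. Terminal equators are always solved.

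No constant here depends on $i$, so the induction continues up to $i=\ell$. Finally $2\hh\eps\ell=\theta(|m|/\tau)^{1/(n-1)}+O(\eps)$, and \eqref{E_ai} gives \eqref{E_end}.
\end{proof}

\subsection{Gluing}

\begin{proposition}\label{P_close}
All bodies are solved, all equators are attached, and $\hat\alpha_k=\alpha_k$ for every anchor string.
\end{proposition}
\begin{proof}
Fix a load string. Its initial body $N$ is solved, and $\delta\leq Cd^{1-\kappa}$ by Definition \ref{D_K} and \eqref{E_load}. So Proposition \ref{P_string} applies. By \eqref{E_load}, the angle in \eqref{E_end} is $\vartheta_*=\pi/2+su(y)+t$, and
\begin{align*}
\cc(\vartheta_*)&=-\sin(su(y)+t)\,\nu_u(y)+s\cos(su(y)+t)\,X_u(y)\\
&=sX(y)-t\nu(y)+O_*(d^2).
\end{align*}
The pole and the rotation of the pivot therefore satisfy
\begin{equation}\label{E_b}
b=\exp_{b^0}\hat b+O_*(d^{1+\gamma}),\qquad R=I+O_*(d).
\end{equation}

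The pivot is solved, and each of its anchor strings has $\delta\leq Cd^{1/2}$. So Proposition \ref{P_string} applies to these strings too, and all their equators are attached and solved. For the $k$-th anchor string, Lemma \ref{L_step}(3) and \eqref{E_uB} show that the geodesic in \eqref{E_end} starts at $b$ in the direction $RY_k/|Y_k|$, up to errors $O_*(d^{1+\gamma})$. As $\theta_k$ stays away from $0$ and $\pi$, \eqref{E_end} can be rewritten as
\begin{equation}\label{E_law}
RY_k=\cY_k(b,\hat\alpha_k)+O_*(d^{n+1+\gamma}).
\end{equation}
For $k\geq1$, this and \eqref{E_b} give
\[
Y_k+R^{-1}D_k=R^{-1}\cY_k(b,\alpha_k)+O_*(d^{n+1+\gamma})=\tau_k\bt_k+O_*(d^{n+1}).
\]
This vector lies in the ball of radius $d^{1/2}\tau_k$ about $\tau_k\bt_k$. By \eqref{T_close} we get $D_k=0$, that is, $\hat\alpha_k=\alpha_k$.

It remains to treat $k=0$. The pivot is joined to all its necks, so the flux of the load string is the sum of the fluxes of the anchor strings. Up to errors $O_*(d^{n+1+\gamma})$, these fluxes are $|m|\dot\cc(\vartheta_*)\wedge b$ and $RY_k\wedge b$. Using \eqref{E_tension}, we obtain
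\[
\sum_kRY_k=|m|\dot\cc(\vartheta_*)+O_*(d^{n+1+\gamma})=\Phi(b^0)+O(d^{n+1-\kappa}).
\]
Since $D_0=\sum_kD_k$, \eqref{E_law} gives $D_0=\Phi(b)-\Phi(b^0)+O(d^{n+1-\kappa})$. By \eqref{E_b} and Lemma \ref{L_stiff},
\[
\mathrm{pr}\,D_0=-\mathsf H\hat b+O(d^{n+1-\kappa}),\qquad\hat b+\mathsf H^{-1}\mathrm{pr}\,D_0=O(d^{1+\kappa}).
\]
So the last projection in \eqref{T_close} is also inactive, and $\mathrm{pr}\,D_0=0$. As $\mathrm{pr}$ is injective on $T_b\Sp^{n+1}$, we get $D_0=0$ and $\hat\alpha_0=\alpha_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_main}]
Remove from the bodies the graphs over the balls $B_{d/2}$, and attach all the necks. Of each terminal equator, keep only the closed hemisphere centered at its entry point. By Lemma \ref{L_glue} and Proposition \ref{P_close}, we obtain a smooth minimal immersion $X':\Sigma'\to\Sp^{n+1}$ of a compact manifold with one boundary sphere for each terminal equator.

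Let $B$ be a terminal equator. Its pole is a vector $\alpha\in\mathcal R$, and $u_B$ is even. Hence
\[
R_BX_{u_B}(-y)=\sigma_\alpha R_BX_{u_B}(y).
\]
In $\Gamma\times\Sigma'$, identify $(g,y)$ with $(g\sigma_\alpha,-y)$ for all $y$ in the boundary sphere belonging to $B$. Do this for every terminal $B$. The map $(g,y)\mapsto gX'(y)$ descends to the resulting closed manifold. It is smooth across the seams, because the two hemispheres meeting at a seam are the two halves of $gR_BX_{u_B}$. So it is a minimal immersion.

Let $\Sigma_d$ be the component containing $\{I\}\times\Sigma'$, or its orientation double cover if that component is not orientable. It is obtained from copies of $N$ and of $S^n$ by connected sums along the edges of a finite connected graph. The edges of a spanning tree give a connected sum of copies of $N$ and $\overline N$. Since $\Sigma_d$ is oriented, each remaining edge adds a summand $S^1\times S^{n-1}$. This proves (1).

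On the copy of $N_d$ in $\{I\}\times\Sigma'$ the immersion is $X_u$, and $\|u\|_{C^{1,\kappa}}\leq Ad^{1-\kappa}$. On $N\setminus\Omega$ we have $\cM(u)=0=\cM(0)$, so interior estimates give $u\to0$ in $C^\infty_{loc}$ there. This proves (2).
\end{proof}

\section{Application and discussion}

\subsection{Topology of closed minimal hypersurfaces}

\begin{proof}[Proof of Corollary \ref{C_top}]
If $\Sigma$ is an oriented immersed hypersurface of $\Sp^{n+1}$, then $T\Sigma\oplus\R^2$ is trivial. If $N$ is a connected summand of $\Sigma$, the complement $N^\circ$ of an open ball in $N$ embeds in $\Sigma$. So $N^\circ$ is stably parallelizable. A stably parallelizable connected manifold with non-empty boundary is parallelizable \cite[Lemma 3.4]{KM}. Hence $N$ is almost parallelizable.

Conversely, let $N$ be almost parallelizable. An open parallelizable $n$-manifold immerses in $\R^n$ \cite{Hirsch}. So $N^\circ\times[0,1]$ immerses in $\R^{n+1}$, and hence in $\Sp^{n+1}$. After rounding corners, its boundary is an immersed copy of $N\#\overline N$. Apply Theorem \ref{T_main} to this immersion, with $\Omega$ the whole manifold.

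Oriented $3$-manifolds are parallelizable. A punctured spin $4$-manifold retracts to a $3$-complex, so it is parallelizable because $\pi_2(SO(4))=0$. A punctured homotopy sphere is contractible.

Finally, let $n\geq4$. A finite presentation of a group defines an oriented $(n+1)$-dimensional handlebody with handles of index at most $2$, whose boundary has the given fundamental group. The framings of the $2$-handles can be chosen so that the handlebody is parallelizable. Its boundary is then almost parallelizable, and van Kampen's theorem completes the proof.
\end{proof}

For example, every closed oriented hyperbolic $3$-manifold occurs in the prime decomposition of a closed minimal hypersurface of $\Sp^4$. In $\Sp^5$ there are closed minimal hypersurfaces with a $K3$ summand, and others whose fundamental group has unsolvable word problem.

\subsection{Approximation by closed minimal hypersurfaces}

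\begin{proof}[Proof of Corollary \ref{C_runge}]
Choose compact connected smooth domains $M_1,M_2\subset M$ with $K\subset\operatorname{int}M_1$ and $M_1\subset\operatorname{int}M_2$. For small $t_0>0$, the map $(y,t)\mapsto\cos t\,X(y)+\sin t\,\nu(y)$ is an immersion of $M_2\times[0,t_0]$. Let $N$ be the boundary of this manifold, with the corners rounded away from $M_1\times\{0\}$. It is connected, because $\partial M_2\neq\emptyset$. Apply Theorem \ref{T_main} with $\Omega=N\setminus(\operatorname{int}M_1\times\{0\})$.
\end{proof}

Two questions are not reached by this method. The first is which almost parallelizable manifolds are summands of closed \emph{embedded} minimal hypersurfaces; any two equators meet, so our examples have many self-intersections. The second is which manifolds occur with no additional summands. In our construction every string carries non-zero flux, so it cannot separate $\Sigma_d$, and summands $S^1\times S^{n-1}$ are always present.

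\section*{Appendix A}

We prove Proposition \ref{P_G}. In the notation of \cite{Bartnik}, $\mathcal W=W^{2,p}_{3/2}$ and $\mathcal L=L^p_{-1/2}$. Consider a manifold with finitely many Euclidean ends, and a second order elliptic operator that is asymptotic to the Laplacian on the ends as in \eqref{E_J}. Such an operator is Fredholm from $W^{2,p}_\mu$ to $L^p_{\mu-2}$ whenever $\mu$ is not an integer \cite{LM,Bartnik}. It therefore suffices to show that the annihilator of the range of $J$ is trivial.

The operator $J$ is formally self-adjoint. So an element $\varphi$ of the annihilator solves $J\varphi=0$ and lies in the dual space $L^{p/(p-1)}_{1/2-n}$. Interior estimates give $\varphi=O(r^{1/2-n})$. Let $\nu_\cC$ and $A_\cC$ be the unit normal and the second fundamental form of $\cC$. Then $g=\IP{T}{\nu_\cC}\varphi$ satisfies $(\Delta_\cC+|A_\cC|^2)g=0$ and has the same decay.

Write the metric of $\cC$ as $dt^2+r(t)^2g_{S^{n-1}}$. The coefficient $g_k(t)$ of a spherical harmonic of degree $k$ in $g$ solves
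\[
r^{1-n}(r^{n-1}g_k')'+\big(|A_\cC|^2-\lambda_kr^{-2}\big)g_k=0,\qquad\lambda_k=k(k+n-2).
\]
For $k=0$, vertical translation and dilation give two solutions. Their limits at the two ends are $(1,-1)$ and $(\hh,\hh)$. No non-trivial combination tends to zero at both ends, so $g_0=0$.

For $k=1$, horizontal translations give the positive solution $r^{1-n}$. For $k\geq1$, the quotient $\psi=r^{n-1}g_k$ therefore satisfies
\[
(r^{1-n}\psi')'=(\lambda_k-\lambda_1)\,r^{-n-1}\psi,\qquad\psi=O(r^{-1/2}).
\]
Since $\lambda_k\geq\lambda_1$, the maximum principle gives $\psi=0$. Hence $\varphi=0$. \qed

\end{document}
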